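# Almost-linear-time approximation schemes for entrywise $\ell_p$ low-rank approximation, for every finite $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p\in[0,\infty)$ we compute a $(1+\varepsilon)$-approximate entrywise $\ell_p$ rank-$k$ approximation of an $n\times d$ matrix in time $(nd)^{1+o(1)}+2^{\mathrm{poly}(k/\varepsilon)}$, up to a factor polynomial in the bit length of the entries. The output has rank at most $k$. Previously, no polynomial-time approximation scheme was known for $p>2$ unless $p$ is an even integer, and no fixed-parameter scheme over the reals was known for any $p\ne2$. The result extends to finite fields and to tensors. The main tool is a new strong coreset, which we analyze by using lopsided embeddings as a counting device.

## 1. Introduction

Write $\|X\|_p^p=\sum_{i,j}|X_{ij}|^p$, where $|t|^0$ is $1$ for $t\neq0$ and $0$ for $t=0$. Entrywise $\ell_p$ low-rank approximation asks for a matrix $X$ of rank at most $k$ that minimizes $\|A-X\|_p^p$. The case $p=2$ is solved by the singular value decomposition. The cases $p=1$ (robust PCA) and $p=0$ (matrix rigidity) are NP-hard already for $k=1$ [GV].

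### Previous results

The best previous results known to us are listed below, for $n\ge d$. The approximation factor is $1+\varepsilon$ unless stated otherwise.

| Setting | Time | Restriction | Source |
|---|---|---|---|
| $0<p<2$ | $n^{\mathrm{poly}(k/\varepsilon)}$ | polynomially bounded integer entries | [BBB+] |
| $1\le p<2$ | $2^{\mathrm{poly}(k/\varepsilon)}+\mathrm{poly}(nd)$ | output rank $3k$ | [MW] |
| even $p>2$ | $n^{\mathrm{poly}(k/\varepsilon)}$ | polynomially bounded integer entries | [ABH] |
| other $p>2$ | $n^{\mathrm{poly}(k/\varepsilon)}$ | factor $3+\varepsilon$ | [BBB+] |
| $p=0$, reals | $n^{2^{\mathrm{poly}(k/\varepsilon)}}$ | | [CFG+] |
| $p=0$, fixed finite field | $n\,d^{\mathrm{poly}(k/\varepsilon)}$ | | [BBB+] |
| $p=0$, $\mathbb F_2$ | (almost) linear in $nd$ | doubly exponential in $k$ | [BBB+, FGL+] |
| $p=0$, $\mathbb F_2$ | $2^{\mathrm{poly}(k/\varepsilon)}\mathrm{poly}(nd)$ | output rank $O(k\log n/\varepsilon)$ | [VVWZ] |
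| $p=1$, order-3 tensors | $n^{\tilde O(k)}2^{\tilde O(k^3)}$ | factor $\tilde O(k^{3/2})$ | [SWZ] |

Anderson, Bakshi and Hopkins [ABH] leave the case of odd $p$ open. Cohen-Addad et al. [CFG+] note that their running time is doubly exponential and not fixed-parameter tractable, and call improving it the main question arising from their work. We resolve both questions.

### New results

In algorithmic statements, $p$ is a fixed rational or, more generally, a polynomial-time computable real. The parameter $L$ bounds the bit length of each input number. Constants and polynomials may depend on $p$.

**Theorem 1 (matrices).** Fix $p\in[0,\infty)$. Given $A\in\mathbb Q^{n\times d}$, $k\geq1$ and $\varepsilon\in(0,1)$, a randomized algorithm outputs $U\in\mathbb R^{n\times k}$ and $V\in\mathbb R^{k\times d}$ such that, with probability at least $0.9$,
$$\|A-UV\|_p^p\le(1+\varepsilon)\min_{\operatorname{rank}X\le k}\|A-X\|_p^p .$$
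Its running time is
$$\big((nd)^{1+o(1)}+2^{\mathrm{poly}(k/\varepsilon)}\big)\,\mathrm{poly}(L),$$
where the $o(1)$ does not depend on $k$ or $\varepsilon$. The output is rational if $p>0$. If $p=0$ it is real algebraic, as in [CFG+]. For $p=0$ the theorem also holds over every fixed finite field.

**Theorem 2 (tensors).** Fix $p\in[0,\infty)$ and $\tau\ge2$. Let $A$ be a rational tensor of order $\tau$ with $N$ entries, and let $\mathrm{OPT}$ be the infimum of $\|A-X\|_p^p$ over sums $X$ of $k$ rank-one tensors. Given $\varepsilon,\gamma\in(0,1)$, with probability at least $0.9$ one can find such a sum of cost at most $(1+\varepsilon)\mathrm{OPT}+\gamma$ in time
$$\big(N^{1+o(1)}+2^{\mathrm{poly}(k/\varepsilon)}\big)\,\mathrm{poly}(L,\log(1/\gamma)).$$
For $p=0$ the term $\gamma$ is absent, and fixed finite fields are also allowed.

The additive term is needed for tensors because the infimum can be zero without being attained.

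Both theorems rest on a coreset. An *instance* is a matrix $A\in\mathbb F^{n\times d}$ with positive row weights $r_i$ and positive column weights $c_j$. Here $\mathbb F=\mathbb R$ if $p>0$, and $\mathbb F$ is any field if $p=0$. For a vector $x$ and a subspace $F\subseteq\mathbb F^d$, put
$$\nu(x)=\sum_jc_j|x_j|^p,\qquad \nu(x,F)=\inf_{y\in F}\nu(x-y),\qquad \operatorname{cost}(F)=\sum_i r_i\,\nu(A_i,F).$$

**Theorem 3 (strong coreset).** Let $p\in[0,\infty)$ and $\varepsilon,\beta\in(0,1)$. Every instance has weights $r'_i\ge0$, of which at most $s=\mathrm{poly}(k\log(2nd/\beta)/\varepsilon)$ are nonzero, such that
$$\sum_i r_i'\,\nu(A_i,F)=(1\pm\varepsilon)\operatorname{cost}(F)\qquad\text{for all }F\text{ with }\dim F\le k.$$
For inputs over $\mathbb Q$ or a fixed finite field, with rational weights, such $r'$ can be found with probability $1-\beta$ in time $nd\,s^{O(k)}\mathrm{poly}(L)$.

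Known strong coresets for "$\ell_p$ subspace approximation" (see [LMW]) preserve $p$-th powers of *Euclidean* distances, which is a different objective.

Under the complexity hypotheses of [BBB+], time $2^{k^{\Omega(1)}}$ is necessary for $1<p<2$, for $p>2$, and over finite fields. (Their doubly exponential lower bound concerns a more general problem that includes the Boolean semiring.) Section 8 shows that Theorem 1 does not extend to $p=\infty$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$. We have not optimized the polynomials.

### The idea

In their work on distributed $\ell_p$ regression, Li, Lin and Woodruff [LLW] use the fact that regression needs only a *lopsided* embedding, a notion that also appears in [CW]. Such a map contracts no candidate residual, and it does not dilate one distinguished residual. The small regression problem it produces can be left implicit.

We apply this idea to the $n$ regression problems $\nu(A_i,F)$, with two changes.

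First, the embedding in [LLW] uses $p$-stable variables, which do not exist for $p>2$. We instead sample coordinates and correct the estimate so that it is exact at the distinguished residual. The truncation used for this comes from active regression [MMWY, CLS], as in Appendix B of [LLW].

Second, our embedding depends on the unknown subspace $F$, so the coreset algorithm cannot compute it. We use it to *count*. Its existence shows that all $n$ distances to $F$ are approximately determined by a few coordinates of $F$. There are therefore few essentially different distance vectors, and a union bound proves Theorem 3.

The objective is symmetric in rows and columns. Applying Theorem 3 alternately leaves a matrix of side $\mathrm{poly}(k\log\log(nd)/\varepsilon)$, which we solve by exhaustive search.

We also use sensitivity bounds in the style of [VX] and merge-and-reduce [HM]. Dimension reduction used only in the analysis of a coreset has precedent in Euclidean clustering [HV].

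## 2. Preliminaries

Put $q=\max(1,p)$, $D=2^{q-1}$ and $H_n=\sum_{i\le n}1/i$. The letter $C$ denotes constants depending only on $p$.

A *gauge* is a nonnegative function $\varphi$ on a vector space such that
$$\varphi(\lambda x)=|\lambda|^p\varphi(x),\qquad \varphi(x_1+\dots+x_t)\le t^{q-1}\sum_l\varphi(x_l).$$
Examples are $\nu$, $\nu(\cdot,F)$ and $x\mapsto|\langle x,z\rangle|^p$.

For scalars $a,b$ and $0<\delta\le1$,
$$\big||a+b|^p-|a|^p\big|\le\delta|a|^p+C\delta^{1-q}|b|^p.\tag{1}$$
For $p\le1$ this follows from subadditivity. For $p>1$ the left side is at most $C(|a|^{p-1}|b|+|b|^p)$, and Young's inequality gives (1).

Let $j_1,\dots,j_m$ be independent samples from a positive probability vector $\pi$. For a real vector $v$, write
$$\operatorname{sum}(v)=\sum_jv(j),\qquad \operatorname{est}(v)=\frac1m\sum_t\frac{v(j_t)}{\pi(j_t)},\qquad \|v\|_\pi=\max_j\frac{|v(j)|}{\pi(j)}.$$
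Both $|\operatorname{sum}(v)|$ and $|\operatorname{est}(v)|$ are at most $\|v\|_\pi$.

**Fact A.** Let $\mathcal V$ be a family of vectors such that either

- (a) $|\mathcal V|\le Q$, or
- (b) the vectors are nonnegative, and there are at most $Q$ distinct level sets $\{j:v(j)>\theta\pi(j)\}$ with $v\in\mathcal V$ and $\theta\ge0$.

If $m\ge2\eta^{-2}\ln(2Q/\beta)$, then with probability at least $1-\beta$, every $v\in\mathcal V$ satisfies $|\operatorname{est}(v)-\operatorname{sum}(v)|\le\eta\|v\|_\pi$.

Case (a) is Hoeffding's inequality with a union bound. For (b), apply (a) to the vectors $\pi\mathbf 1_Z$, where $Z$ is a level set, and use $v=\int_0^{\|v\|_\pi}\pi\mathbf 1_{\{v>\theta\pi\}}\,d\theta$.

**Fact B** [W, PR, RBG]. A list of $a$ polynomials of degree at most $\Delta\geq 1$ in $b$ variables has at most $(Ca\Delta)^b$ sign patterns in $\{-,0,+\}^a$ over $\mathbb R$. Over any field it has at most $(Ca\Delta)^b$ zero patterns.

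**Fact C** [BPR]. Consider $a$ real polynomial equations and inequalities of degree at most $\Delta$ in $b$ variables, with $L$-bit rational coefficients. In time $(2a\Delta)^{O(b)}\mathrm{poly}(L)$ one can decide feasibility and, if the system is feasible, output a solution in an explicitly represented real number field $\mathbb Q(\vartheta)$. Arithmetic in this field and approximation to $t$ bits take time polynomial in the representation length and $t$.

## 3. Good bases

**Lemma 4.** Let $v_1,\dots,v_n$ be vectors with positive weights $w_i$. There is a basis $(v_l)_{l\in J}$ of their span such that the expansions $v_i=\sum_{l\in J}\lambda_{il}v_l$ satisfy $w_i|\lambda_{il}|^p\le w_l$.

*Proof.* Fix coordinates on the span, and choose a basis $J$ maximizing $|\det(v_J)|^p\prod_{l\in J}w_l$. By Cramer's rule, replacing $l\in J$ by $i\notin J$ multiplies this quantity by $|\lambda_{il}|^pw_i/w_l$. For $i\in J$ the claim is trivial. ∎

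A basis within a factor $2$ of the maximum gives $w_i|\lambda_{il}|^p\le 2w_l$. The next lemma allows this slack, so that powers need only be approximated.

**Lemma 5.** Let $v_1,\dots,v_n\in\mathbb F^K$ have positive weights $w_i$. There is a permutation $\rho$ of $[n]$ such that, for every gauge $\varphi$ and every $i$,
$$w_i\varphi(v_i)\le\frac{2K^q}{\rho(i)}\sum_lw_l\varphi(v_l).$$
It can be computed in time $(2n)^{O(K)}\mathrm{poly}(L)$.

*Proof.* Repeatedly remove a basis of the remaining vectors as in Lemma 4, found by enumeration to within a factor $2$. Call these bases $J_1,J_2,\dots$. List the indices in this order with the zero vectors last, and let $\rho(i)$ be the position of $i$.

If $i\in J_t$, then $\rho(i)\le Kt$. For each $u\le t$, expanding $v_i$ in the basis $J_u$ gives
$$w_i\varphi(v_i)\le2K^{q-1}\sum_{l\in J_u}w_l\varphi(v_l).$$
Sum over $u\leq t$, using that the sets $J_u$ are disjoint. ∎

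Let $\mathrm{OPT}=\inf_{\dim F\le k}\operatorname{cost}(F)$. The next lemma is a weighted form of known subset selection bounds [CGK+, BKW].

**Lemma 6.** Some set of at most $k$ rows of $A$ spans a subspace of cost at most $(k+1)^q\,\mathrm{OPT}$.

*Proof.* Fix $F$ of dimension at most $k$ and $\zeta>0$. Write $A_i=X_i+R_i$ with $X_i\in F$ and $\nu(R_i)\le b_i:=\nu(A_i,F)+\zeta$. Apply Lemma 4 to the $X_i$ with weights $1/b_i$, so that $|\lambda_{il}|^pb_l\le b_i$. Then
$$\nu\Big(A_i-\sum_{l\in J}\lambda_{il}A_l\Big)=\nu\Big(R_i-\sum_{l\in J}\lambda_{il}R_l\Big)\le(k+1)^qb_i.$$
Multiply by $r_i$ and sum. There are finitely many sets $J$, so we may let $\zeta\to0$ and take the infimum over $F$. ∎

## 4. A lopsided embedding for every $p$

Let $G=\{(\langle g_j,z\rangle)_{j\le d}:z\in\mathbb F^K\}$ be a subspace of $\mathbb F^d$, and let $0<\delta\le1$. Take $\rho$ from Lemma 5 for the vectors $g_j$ with weights $c_j$. Put
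$$\pi(j)=\frac1{\rho(j)H_d},\qquad S=2K^qH_d,\qquad \Lambda=S\delta^{-q}.$$
Lemma 5 gives
$$c_j|y_j|^p\le S\pi(j)\nu(y)\qquad\text{for all }y\in G.\tag{2}$$

For $e\in\mathbb F^d$, call $j$ *light for $e$* if $c_j|e_j|^p\le\Lambda\pi(j)\nu(e)$. Sample $j_1,\dots,j_m$ from $\pi$ and define
$$\tilde\nu_e(x)=\nu(e)+\frac1m\sum_{t:\ j_t\text{ light for }e}\frac{c_{j_t}}{\pi(j_t)}\big(|x_{j_t}|^p-|e_{j_t}|^p\big).$$
This function reads at most $m$ coordinates of $x$, and it is exact at $x=e$.

**Lemma 7.** There is a constant $C_0\geq1$, depending only on $p$, with the following property. Let $e_1,\dots,e_n\in\mathbb F^d$ and $m\ge CK(\Lambda/\delta)^2\log(2nd/\beta)$. With probability at least $1-\beta$,
$$|\tilde\nu_{e_i}(x)-\nu(x)|\le C_0\delta\big(\nu(x)+\nu(e_i)\big)\qquad\text{for all }i\text{ and all }x\in e_i+G.$$

*Proof.* Fix $e=e_i$, and write $x=e+y$ with $y\in G$.

Let $Z$ be the set of coordinates that are not light for $e$. Then $\pi(Z)\le1/\Lambda$, and $Z$ is empty if $e=0$. By (2), $\sum_{j\in Z}c_j|y_j|^p\le\delta^q\nu(y)$. Hence (1) gives
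$$\Big|\sum_{j\in Z}c_j\big(|e_j+y_j|^p-|e_j|^p\big)\Big|\le\delta\nu(e)+C\delta\nu(y).\tag{3}$$

For the light coordinates, put $v_y(j)=\mathbf 1[j\notin Z]\,c_j|e_j+y_j|^p$. By (2) and the definition of lightness,
$$\|v_y\|_\pi\le D\Lambda(\nu(e)+\nu(y)).$$

We count the level sets of these vectors. If $p>0$, then for $j\notin Z$ the condition $v_y(j)>\theta\pi(j)$ reads
$$|e_j+\langle g_j,z\rangle|>\xi\,(\pi(j)/c_j)^{1/p},\qquad \xi=\theta^{1/p}.$$
So the level set is determined by the signs of $2d$ affine functions of $(z,\xi)$. If $p=0$, it is determined by the zero pattern of $d$ affine functions of $z$, together with one of at most $d+1$ sets $\{j:c_j>\theta\pi(j)\}$. By Fact B there are at most $n(Cd)^{K+1}$ level sets over all $i$, $y$ and $\theta$.

Apply Fact A(b) with $\eta=\delta/\Lambda$. With probability at least $1-\beta$, for all $i$ and $y$,
$$|\operatorname{est}(v_y)-\operatorname{sum}(v_y)|\le D\delta(\nu(e)+\nu(y)).$$
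We have $\tilde\nu_e(x)=\nu(e)+\operatorname{est}(v_y)-\operatorname{est}(v_0)$. On the other hand, $\nu(x)$ equals $\nu(e)+\operatorname{sum}(v_y)-\operatorname{sum}(v_0)$ plus the sum in (3). The two therefore differ by at most $C\delta(\nu(e)+\nu(y))$. Finally, $\nu(y)\le D(\nu(x)+\nu(e))$. ∎

For $e=0$, the function $\tilde\nu_0$ is a reweighting of at most $m$ coordinates that preserves $\nu$ on $G$ within $1\pm C_0\delta$.

## 5. The coreset

Fix a matrix $B$ of rank at most $k$, and put $E=A-B$. For $\dim F\le k$ define
$$f_F(i)=r_i\nu(A_i,F),\qquad \mu(i)=r_i\nu(E_i),$$
$$T_F=\sum_i\big(f_F(i)+\mu(i)\big),\qquad \bar f_F(i)=f_F(i)+\mu(i)+T_F/n.$$

### 5.1 There are few distance vectors

**Lemma 8.** Let $0<\delta\le1/C_0$ and $\Lambda=2(2k)^qH_d\,\delta^{-q}$. There is a finite set $\mathcal V\subset\mathbb R^n$ with
$$\log|\mathcal V|\le\mathrm{poly}(k\log(2nd)/\delta)$$
and the following property. For every $F$ of dimension at most $k$ there are $v,v'\in\mathcal V$ and $u\ge0$ such that, coordinatewise,
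$$|f_F-v-uv'|\le C_0\delta\,\bar f_F,\qquad |v|\le\Lambda\mu.$$

*Proof.* Include $0$ in $\mathcal V$. This handles $T_F=0$, so assume $T_F>0$.

**Step 1: a short record.** Apply Lemma 7 to $G=F+\operatorname{rowspan}(B)$, with $K=2k$, $e_i=E_i$ and $\beta=1/2$. The sample size $m=\mathrm{poly}(k\log(2nd)/\delta)$ does not depend on $F$. Fix a successful sample, and call
$$\big(j_t,\rho(j_t)\big)_{t\le m}$$
the *record* of $F$. There are at most $d^{2m}$ records.

The record determines each $\pi(j_t)$, and hence whether $j_t$ is light for $E_i$. It therefore determines
$$\omega_{it}=\frac{r_ic_{j_t}}{m\,\pi(j_t)}\mathbf 1[j_t\text{ light for }E_i],\qquad v(i)=\mu(i)-\sum_t\omega_{it}|E_{ij_t}|^p.$$
By lightness, the last sum lies in $[0,\Lambda\mu(i)]$. Thus $|v|\le\Lambda\mu$.

Parametrize $x\in F$ linearly by $z\in\mathbb F^k$, so that $x_{j_t}=\langle a_t,z\rangle$ for some $a_1,\dots,a_m\in\mathbb F^k$. Put
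$$h(i)=\min_z\sum_t\omega_{it}\,|A_{ij_t}-\langle a_t,z\rangle|^p.$$
The minimum exists. For $p=0$ the sum takes finitely many values. For $p>0$ it is continuous and coercive on the projection of $F$ to the coordinates with $\omega_{it}>0$.

By definition, $v(i)+h(i)=\min_{x\in F}r_i\tilde\nu_{E_i}(A_i-x)$. For $x\in F$ we have $A_i-x\in E_i+G$, so Lemma 7 applies. Taking infima over $x$ in its upper and lower bounds gives
$$|f_F-v-h|\le C_0\delta(f_F+\mu).\tag{4}$$

Now fix the record. It remains to approximate $h$ by a multiple of one of a few vectors.

**Step 2: the case $p=0$.** The value $h(i)$ is determined by which subsets of the equations $\langle a_t,z\rangle=A_{ij_t}$ are solvable. By the rank criterion, this is determined by which minors vanish in the $m\times(k+1)$ matrix with rows $(a_t,A_{ij_t})$.

Over all $i$ there are at most $n(2m+2)^{k+1}$ minors. Each is a polynomial of degree at most $k+1$ in the $km$ entries of the $a_t$. By Fact B, the vector $h$ has at most $\exp(O(k^2m\log(2nm)))$ possible values. Take $v'=h$ and $u=1$.

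**Step 3: the case $p>0$.** By (4), $h(i)\le 2f_F(i)+(\Lambda+1)\mu(i)\le2\Lambda T_F$. Put
$$u=\frac{\delta T_F}{nm},\qquad M=\lceil2\Lambda nm/\delta\rceil.$$
Call $b\in\{0,\dots,M\}^m$ *feasible for $i$* if some $z$ satisfies
$$\omega_{it}|A_{ij_t}-\langle a_t,z\rangle|^p\le b_tu\qquad\text{for all }t.\tag{5}$$
Let $v'(i)$ be the least value of $\sum_tb_t$ over feasible $b$. Rounding each term at a minimizer up to a multiple of $u$ produces a feasible $b$, and we obtain
$$h(i)\le uv'(i)\le h(i)+\delta T_F/n.$$
Together with (4), this is the required approximation.

To count the vectors $v'$, put $\xi=u^{1/p}$. A constraint in (5) is vacuous if $\omega_{it}=0$. Otherwise it is the pair of linear inequalities
$$\pm\langle a_t,z\rangle\le\pm A_{ij_t}+(b_t/\omega_{it})^{1/p}\xi.$$
Stack the coefficients and right-hand sides for all choices of $i$, $t$, $b_t$ and the sign. This gives a matrix with $k+1$ columns and at most $R=2nm(M+1)$ rows. For a fixed record, its entries are fixed affine functions of the $km+1$ real parameters $(a_1,\dots,a_m,\xi)$.

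The signs of the minors of this matrix determine the feasibility of every subsystem $Yz\le y$. To see this, restrict $z$ to be supported on a column basis $J$ of $Y$. This preserves feasibility, and the resulting polyhedron has a vertex if it is nonempty. So the subsystem is feasible exactly when one of the points $z_J=Y_{IJ}^{-1}y_I$, with $Y_{IJ}$ nonsingular, satisfies it. (If $Y=0$, the only point to test is $z=0$.) At such a point, the slack of each remaining constraint is a ratio of two minors of $[Y\,|\,y]$, up to a sign fixed by the indices.

There are at most $(2R+2)^{k+1}$ minors, each of degree at most $k+1$. By Fact B, the vector $v'$ has at most $\exp(O(k^2m\log R))$ possible values.

In either case, let $\mathcal V$ contain all the vectors $v$ and $v'$ arising from all records. ∎

### 5.2 Sampling rows

Now assume
$$\sum_i\mu(i)\le4(k+1)^q\,\mathrm{OPT}.\tag{6}$$
Such a $B$ exists by Lemma 6. It gives $T_F\le Ck^q\operatorname{cost}(F)$ for every $F$ of dimension at most $k$.

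Write $B_i=z_iV$ with $z_i\in\mathbb F^k$. Let $\rho_1$ be the permutation from Lemma 5 for the $z_i$ with weights $r_i$. Let $\rho_2$ sort the values $\mu(i)$ in decreasing order, using estimates in $[\mu(i),2\mu(i)]$. Then $\mu(i)\le2T_F/\rho_2(i)$. Define the probability vector
$$\sigma(i)=\frac1{2H_n}\Big(\frac1{\rho_1(i)}+\frac1{\rho_2(i)}\Big).$$

**Lemma 9.** Draw $s=\mathrm{poly}(k\log(2nd/\beta)/\varepsilon)$ rows independently from $\sigma$, and give each draw $i$ the weight $r_i/(s\sigma(i))$. With probability at least $1-\beta$, the resulting weights satisfy the inequality of Theorem 3.

*Proof.* Apply Lemma 5 with the gauge $z\mapsto\nu(zV,F)$. It gives
$$r_i\nu(B_i,F)\le\frac{2k^q}{\rho_1(i)}\sum_lr_l\nu(B_l,F)\le\frac{2Dk^qT_F}{\rho_1(i)}.$$
Also $f_F(i)\le D\mu(i)+Dr_i\nu(B_i,F)$ and $1/n\le1/\rho_1(i)$. Combining these bounds,
$$\|\bar f_F\|_\sigma\le\Gamma\operatorname{cost}(F),\qquad\text{where }\Gamma=Ck^{2q}H_n.$$

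Take $\mathcal V$ and $\Lambda$ from Lemma 8 with $\delta=\varepsilon/(C'\Gamma)$, for a large constant $C'$. Apply Fact A(a) to $\mathcal V$ with $\eta=\delta/\Lambda$. The required sample size is of the stated form. Assume the conclusion of Fact A holds.

For any $F$, write $f_F=v+uv'+w$ as in Lemma 8. Then
$$\|w\|_\sigma\le C_0\delta\Gamma\operatorname{cost}(F),\qquad \|v\|_\sigma\le\Lambda\Gamma\operatorname{cost}(F).$$
Since $uv'=f_F-v-w$, we also have $\|uv'\|_\sigma\le3\Lambda\Gamma\operatorname{cost}(F)$. The conclusion of Fact A is invariant under scaling, so it applies to $uv'$. Therefore
$$|\operatorname{est}(f_F)-\operatorname{cost}(F)|\le\eta\big(\|v\|_\sigma+\|uv'\|_\sigma\big)+2\|w\|_\sigma\le(4+2C_0)\delta\Gamma\operatorname{cost}(F).$$
This is at most $\varepsilon\operatorname{cost}(F)$ when $C'\geq4+2C_0$. ∎

## 6. Computing the coreset

In this section $P$ denotes a quantity bounded by $\mathrm{poly}(k\log(2nd/\beta)/\varepsilon)$. Costs are sums of nonnegative terms, so they can be evaluated to any inverse-polynomial relative accuracy in floating point. All sampling probabilities are rational. The error from simulating them with random bits is absorbed into $\beta$.

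**Merge-and-reduce.** Suppose we have $n$ weighted items and a family of nonnegative cost functions on items. Suppose also that a procedure reduces any weighted subcollection to at most $s$ reweighted items. It preserves all total costs within $1\pm\varepsilon/(2\log_2(2n))$ and fails with probability at most $\beta/n$.

Put the items at the leaves of a balanced binary tree, and at each internal node reduce the union of the children's outputs. This uses fewer than $n$ calls, each on at most $2s$ items. With probability $1-\beta$, the output at the root preserves all costs within $1\pm\varepsilon$.

In both uses below, $s\le P$, and a call multiplies weights by rationals of $\mathrm{poly}(s)$ bits. All weights therefore have $L+\mathrm{poly}(P)$ bits.

**Lemma 10 (regression).** Given $V\in\mathbb F^{k\times d}$ and $a\in\mathbb F^d$, with probability $1-\beta$ one can find $z$ with
$$\nu(a-zV)\le(1+\varepsilon)\,\nu(a,\operatorname{rowspan}V)$$
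in time $d\,P^{O(k)}\mathrm{poly}(L)$. The bit length of $z$ is $\mathrm{poly}(P,L)$. The data are rational or, if $p=0$, may lie in a fixed finite field or in a number field whose description is counted in $L$.

*Proof.* Treat the $d$ columns of $\binom Va$ as items, with cost functions $g\mapsto|\langle g,z'\rangle|^p$ for $z'\in\mathbb F^{k+1}$. Use merge-and-reduce, with the case $e=0$ of Lemma 7 as the procedure. By Lemma 5, each call takes time $P^{O(k)}\mathrm{poly}(L)$.

We obtain at most $P$ reweighted coordinates that preserve $\nu(a-zV)$ within $1\pm\varepsilon/10$ for all $z$. It suffices to solve this small problem within $1+\varepsilon/10$. Delete dependent rows of the restricted matrix $V$, so that it has full row rank $k'\le k$. The case $k'=0$ is trivial.

If $p\le1$, some minimizer satisfies $k'$ linearly independent equations $(zV)_j=a_j$:

- For $0<p\le1$, these hyperplanes divide $\mathbb R^{k'}$ into pointed polyhedra. On each one the objective is concave and nonnegative, so it is minimized at a vertex.
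- For $p=0$, take a maximal independent set of the equations that a minimizer satisfies, and extend it to $k'$ independent equations. Their solution satisfies every equation that the minimizer did.

So we enumerate the at most $P^k$ candidates. For $p=0$ this uses only field operations, zero tests and comparisons of rational weights.

If $p>1$, first test by linear algebra whether the optimum is zero. If it is not, standard determinant bounds show that it is at least $2^{-\mathrm{poly}(P,L)}$, and that a minimizer has norm at most $2^{\mathrm{poly}(P,L)}$. The objective is convex, so the ellipsoid method [GLS] finds a rational solution of the required accuracy in time $\mathrm{poly}(P,L)$. ∎

**Proof of Theorem 3.** Existence is Lemma 9. For the algorithm, use merge-and-reduce on the rows, with Lemma 9 as the procedure.

On a block of at most $2s$ rows, enumerate all sets of at most $k$ rows. Regress every row of the block on each set within a factor $2$, using Lemma 10. Keep a result whose total cost is within a factor $2$ of the best one found. By Lemma 6, this gives a matrix $B$ satisfying (6) for the block. Then compute $\rho_1$ and $\rho_2$, and sample.

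Each block takes time $d\,P^{O(k)}\mathrm{poly}(L)$. There are $nP^{O(k)}$ randomized calls in total. Dividing the failure probability among them changes $P$ only polynomially. ∎

## 7. The approximation schemes

A weighted tensor instance has a positive weight vector for each of its $\tau$ modes. The weight $w_\iota$ of an entry $\iota$ is the product of the weights of its indices. A solution consists of $\tau$ factor matrices with $k$ columns each. It represents
$$X=\sum_{l\le k}U^{(1)}_l\otimes\dots\otimes U^{(\tau)}_l$$
and has cost $\sum_\iota w_\iota|A_\iota-X_\iota|^p$. Matrices are the case $\tau=2$. Constants in this section may depend on $\tau$.

### 7.1 Small instances

**Lemma 11.** On an instance with $N'$ entries, a solution of cost at most $(1+\varepsilon)\mathrm{OPT}+\gamma$ can be found in time $2^{\mathrm{poly}(N'k/\varepsilon)}\mathrm{poly}(L,\log(1/\gamma))$. It is rational if $p>0$. If $p=0$ it is exactly optimal, and over $\mathbb R$ it lies in a single number field.

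*Proof.* There are at most $\tau kN'$ unknowns, and each $X_\iota$ is a polynomial of degree $\tau$ in them. Over a fixed finite field, enumerate all assignments. For $p=0$ over $\mathbb R$, enumerate the sets of entries on which $X$ must equal $A$. Apply Fact C to each, and take a feasible set of largest weight.

Now let $p>0$. Try $T=\gamma,2\gamma,4\gamma,\dots$ until $T$ exceeds an upper bound on the cost of $X=0$. For each $T$ put $u=\varepsilon T/(8N')$, and try all integer vectors $b$ with $0\le b_\iota\le\lceil8N'/\varepsilon\rceil$. Choose rationals $\theta_\iota\geq0$ with
$$b_\iota u\le w_\iota\theta_\iota^p\le(b_\iota+1)u,$$
and apply Fact C to the system $-\theta_\iota\le A_\iota-X_\iota\le\theta_\iota$.

If the system is feasible, round the factors to rationals so that the cost increases by at most $u$. The factors have magnitude at most exponential in their representation length, and $|t|^p$ is Hölder continuous on bounded intervals. Hence a number of bits polynomial in that length, the input length and $\log(2+1/u)$ suffices. The rounded solution has cost at most
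$$u+u\sum_\iota(b_\iota+1).\tag{7}$$
Return the solution for which (7) is smallest.

To bound its cost, consider the first $T>\mathrm{OPT}$. It satisfies $T\le2\,\mathrm{OPT}+\gamma$. Take a solution of cost less than $\min(T,\mathrm{OPT}+u)$, and round each of its entry costs up to a multiple $b_\iota u$ of $u$. This $b$ is tried and is feasible. For it, (7) is at most
$$\mathrm{OPT}+4N'u=\mathrm{OPT}+\varepsilon T/2\le(1+\varepsilon)\mathrm{OPT}+\gamma.\qquad∎$$

### 7.2 Proof of Theorem 2

Let $\varepsilon'=\varepsilon/(100\tau)$. We may assume $N\geq16$, since otherwise Lemma 11 applies directly.

**Reducing one mode.** Flatten an instance $I$ into a matrix whose rows are indexed by the chosen mode. The column weights are products of the weights of the other modes. Apply Theorem 3 with accuracy $\varepsilon'$ and failure probability $1/(100\tau)$, and delete the rows of weight zero. This gives a weighted tensor instance $I'$.

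Fix the factors of all the other modes, and let $F$ be the span of their $k$ tensor products. The best cost achievable with the remaining factor is $\operatorname{cost}_I(F)$ in $I$ and $\operatorname{cost}_{I'}(F)$ in $I'$. The coreset preserves this value for every $F$, so
$$\mathrm{OPT}(I')\le(1+\varepsilon')\,\mathrm{OPT}(I).$$

Conversely, a solution of $I'$ of cost $Z$ determines a subspace $F$ with $\operatorname{cost}_I(F)\le Z/(1-\varepsilon')$. Regress each row of $I$ on $F$ using Lemma 10, with failure probability $1/(100\tau N)$ per row. This *lifts* the solution to one of $I$, of cost at most $Z(1+\varepsilon')/(1-\varepsilon')$.

**The algorithm.**

1. Reduce each mode once. The instance now has $\mathrm{poly}(k\log N/\varepsilon)$ entries.
2. Reduce each mode once more. The size in Theorem 3 depends on the current dimensions, but not on the weights or entries. The instance therefore now has $N'=\mathrm{poly}(k\log\log N/\varepsilon)$ entries.
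3. Apply Lemma 11 with parameters $\varepsilon'$ and $\gamma/2$.
4. Lift the solution through the $2\tau$ reductions, in reverse order.

All calls succeed with probability at least $0.9$. In that case the output has cost at most
$$\Big(\frac{1+\varepsilon'}{1-\varepsilon'}\Big)^{2\tau}\Big((1+\varepsilon')^{2\tau+1}\mathrm{OPT}+\gamma/2\Big)\le(1+\varepsilon)\mathrm{OPT}+\gamma.$$
For $p=0$, Step 3 is exact, so there is no additive term.

**Running time.** Each lift increases bit lengths polynomially, and there are only $2\tau=O(1)$ lifts. For $p=0$, all lifts stay in the field produced in Step 3. The total time is therefore
$$N\,(k\log N/\varepsilon)^{O(k)}\;2^{\mathrm{poly}(k\log\log N/\varepsilon)}\;\mathrm{poly}(L,\log(1/\gamma)).$$
Using $ab\le a^2+b^2$ in the exponents, the first three factors are at most
$$N\cdot2^{(\log\log N)^{O(1)}}\cdot2^t\qquad\text{for some }t=\mathrm{poly}(k/\varepsilon).$$
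If $t\le\sqrt{\log_2 N}$, this is $N^{1+o(1)}$. Otherwise $N\le2^{t^2}$, and it is $2^{O(t^2)}$. ∎

### 7.3 Proof of Theorem 1

For $p=0$ this is Theorem 2 with $\tau=2$.

Let $p>0$. Run at most $k+1$ pivot steps of Gaussian elimination, in time $nd\,\mathrm{poly}(k,L)$. If $\operatorname{rank}A\le k$, this gives an exact factorization.

Otherwise $A$ has a nonsingular $(k+1)\times(k+1)$ submatrix, whose least singular value is at least $2^{-\mathrm{poly}(k,L)}$. Every matrix of rank at most $k$ then differs from $A$ by at least $2^{-\mathrm{poly}(k,L)}$ in some entry. So $\mathrm{OPT}\ge\gamma_0$ for an explicit $\gamma_0=2^{-\mathrm{poly}(k,L)}$. Apply Theorem 2 with accuracy $\varepsilon/2$ and $\gamma=\varepsilon\gamma_0/2$. ∎

## 8. Finiteness of $p$ is necessary

The following is a short adaptation of the coloring reductions for matrix completion in [HMRW, CH].

**Proposition 12.** For some fixed $k$, it is NP-hard to approximate $\min_{\operatorname{rank}X\le k}\max_{i,j}|A_{ij}-X_{ij}|$ within a factor $15/14$.

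*Proof.* For every $c\ge4$, it is NP-hard to distinguish $c$-colorable graphs from graphs of chromatic number at least $\binom c{\lfloor c/2\rfloor}$ [KOWZ]. Fix a large $c$. Choose unit vectors $u_1,\dots,u_c$ in dimension $k-1=O(\log c)$ with $|\langle u_a,u_b\rangle|\le1/4$ for $a\neq b$. Normalized random sign vectors have this property with positive probability.

Given a graph, set $A_{ii}=2$, set $A_{ij}=-2$ on edges, and set all other entries to $0$.

If $\chi$ is a proper $c$-coloring, then $X_{ij}=\langle u_{\chi(i)},u_{\chi(j)}\rangle-1/2$ has rank at most $k$ and error at most $7/4$.

Conversely, suppose $X$ has rank at most $k$ and error at most $15/8$. Its entries lie in $[-4,4]$. For each edge $ij$ we have $X_{ii}\ge1/8$ and $X_{ji}\le-1/8$, so rows $i$ and $j$ are at $\ell_\infty$ distance at least $1/4$. By the volume bound, the $\ell_\infty$ ball of radius $4$ in the row space of $X$ is covered by $81^k$ balls of radius $1/10$. Coloring each vertex by a ball that contains its row gives a proper coloring. It uses $81^k=c^{O(1)}<\binom c{\lfloor c/2\rfloor}$ colors. ∎
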